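\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}[section]
\newtheorem{Question}{Question}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\diam}{diam}

\title{Irrelevance of loops in lattice animals and large subcritical percolation clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study two models of branched polymers on $\Z^d$, $d\geq 2$: the uniform lattice animal with $n$ edges, and the cluster of the origin in bond percolation with $p<p_c$, conditioned to have $n$ vertices. Both contain order $n$ independent cycles. A prediction going back to Lubensky and Isaacson is that these cycles are irrelevant, so that large clusters look like trees. In this paper, we prove the geometric form of this prediction in every dimension and for every $p<p_c$. The size of the 2-connected block at a typical vertex has a polynomially decaying tail, uniformly in $n$, and every subsequential Gromov--Hausdorff scaling limit is a real tree. Also, effective resistance agrees with graph distance up to a logarithmic factor. The main work is to bound the number of pairs of edges at which a cluster can be cut into two connected pieces. We do this by moving one piece to an exposed position on the other.
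\end{abstract}

\section{Introduction}

\subsection{Background}

A lattice animal is a finite connected subgraph of $\Z^d$, and a lattice tree is an animal with no cycles. They are the standard lattice models of branched polymers. Animals also appear in percolation, where a subcritical cluster conditioned to be large is a random animal with explicit weights. On the basis of a field theory, Lubensky and Isaacson \cite{LI79} predicted in 1979 that loops are irrelevant in these models: on large scales an animal should be a tree, with the same exponents as a lattice tree. The same behavior is expected of large percolation clusters for every $p<p_c$ \cite{HL81}. This picture is supported by simulations \cite{HNG05}, and it is the starting point for the theory of transport on animals in \cite{HDMSW84}, where resistance is taken to be proportional to graph distance.

Most rigorous results on large-scale behavior concern high dimensions. The lace expansion gives mean-field exponents for both trees and animals when $d$ is large, and for spread-out models when $d>8$; see \cite{HS90,FH19,LS24}. Scaling limits have been obtained for lattice trees in these settings \cite{DS98,CFHP25}, and their extension to animals is conjectured in \cite{S99}. In two and three dimensions, the exact results of Brydges and Imbrie \cite{BI03} apply to a continuum model which is a tree by definition.

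In general dimension, Soteros and Whittington \cite{SW88} related the number of animals with a fixed number of cycles to the number of trees. Such animals are far from typical, however. Trees are exponentially rare among animals \cite{MSW88}, and the pattern theorem of Madras \cite{M99} implies that a typical animal of size $n$ has order $n$ independent cycles. The question is whether these cycles link together into large structures. To our knowledge, in low dimensions it was not even known that an animal of size $n$ typically has no 2-connected subgraph of size comparable to $n$.

We answer this question for all $d\geq 2$. Thm.~\ref{thm: local} below shows that the cycles near a typical vertex form a structure of bounded size, and Thm.~\ref{thm: global} shows that no cycle survives in a scaling limit. The argument needs no small parameter. It rests on the fact that a cycle of length $\ell$ can be cut into two arcs in order $\ell^2$ ways, while a path can be cut into two pieces in only $\ell$ ways. We prove that the number of ways to cut a random animal is smaller, by a power of $\ell$, than long cycles would require.

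\subsection{Formal definitions and main results}

Fix $d\geq 2$. An animal $A$ is a nonempty finite connected subgraph of the nearest-neighbor lattice $\Z^d$. We write $v(A)$ and $e(A)$ for its numbers of vertices and edges, and $d_A$ for its graph distance. We consider two laws $\PP_n$, with expectation $\EE_n$, on animals modulo translation.
\begin{enumerate}
\item[(U)] $\PP_n$ is uniform on the animals with $n$ edges.
\item[(P)] For a fixed $p\in(0,p_c)$, $\PP_n$ is the law of the open cluster of the origin in Bernoulli bond percolation with parameter $p$, conditioned to have $n$ vertices.
\end{enumerate}
All of our statements apply to both. The constants $C,c,\theta>0$ depend only on $d$ and, in model (P), on $p$. They may change from line to line.

A block of a graph is a maximal connected subgraph with no cut vertex of its own. Every edge lies in exactly one block, and two distinct edges lie in the same block if and only if they lie on a common cycle. A self-avoiding path with both ends in a block stays in that block. Let $L_j(A)$ be the number of vertices of $A$ that belong to some block with more than $j$ vertices.

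\begin{Th}\label{thm: local}
There exist $C>0$ and $\theta\in(0,1/2]$ such that for all $n\geq 1$ and $j\geq 2$,
\[
\EE_n\frac{L_j(A)}{v(A)}\leq Cj^{-\theta}.
\]
In particular, with probability tending to one, every block of $A$, and so every cycle, has at most $n^{1-\theta/2}$ vertices.
\end{Th}

In model (P), the left side is the conditional probability that the origin lies in a block with more than $j$ vertices. The next result compares the blocks with the scale of the whole animal. Let $\cN_r(A)$ be the least number of closed $d_A$-balls of radius $r$ that cover the vertices of $A$.

\begin{Th}\label{thm: global}
There exist $C,\theta>0$ such that for all integers $n,r,M\geq 1$,
\[
\PP_n\big(\cN_r(A)\leq M \text{ and some block of $A$ has $d_A$-diameter at least } 4r\big)\leq CM^3r^{-\theta}.
\]
\end{Th}

Our estimates also give the relation used in \cite{HDMSW84}, up to a logarithm. Write $R_A(x,y)$ for the effective resistance when each edge of $A$ has unit resistance.

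\begin{Th}\label{thm: resistance}
There exists $C>0$ such that, with $\PP_n$-probability tending to one, every minimal edge cutset of $A$ has at most $C\log n$ edges, and
\[
\frac{d_A(x,y)}{C\log n}\leq R_A(x,y)\leq d_A(x,y)\quad\text{for all vertices } x,y \text{ of } A.
\]
\end{Th}

The first two theorems have the following consequences for limits. Recall that a real tree is a geodesic metric space in which any two points are joined by a unique arc.

\begin{Cor}\label{cor: limits}
Let $A_n$ have law $\PP_n$.
\begin{enumerate}
\item Root $A_n$ at a uniform vertex. In any subsequential local weak limit, a.s.\ all blocks are finite and simple random walk is recurrent.
\item Let $a_n>0$. If $(A_n,d_{A_n}/a_n)$ converges in law along a subsequence, in the Gromov--Hausdorff topology on compact metric spaces, then the limit is a.s.\ a real tree.
\end{enumerate}
\end{Cor}

We prove the theorems in four steps. In Sec.~\ref{sec: reduction}, we reduce all three to one bound on the ways to split an animal into two connected sides. Splits whose sides touch in few places are counted in Sec.~\ref{sec: few}. For the others, in Sec.~\ref{sec: decouple} we replace the two sides by independent animals which may overlap. In Sec.~\ref{sec: reglue}, we show that having many contacts is exponentially costly for such a pair, and we join the pair back into a single animal. The joining uses Lem.~\ref{lem: translates}, a deterministic inequality for translates of connected sets.

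\begin{Rem}
The prediction of \cite{LI79} also includes the equality of the critical exponents of animals and trees. We do not prove this, nor the existence of scaling limits. Both are open in low dimensions, where the exponents are not known to exist even for trees.
\end{Rem}

Before turning to the theorems, we deduce the corollary from them. We use the Nash-Williams inequality \cite[Sec.~2.5]{LP16}: if the disjoint edge sets $\Pi_i$ each separate $x$ from $y$ (or from infinity), then the corresponding resistance is at least $\sum_i 1/\#\Pi_i$.

\begin{proof}[Proof of Cor.~\ref{cor: limits}]
For item 1, Thm.~\ref{thm: local} bounds by $C(2R+1)^dj^{-\theta}$ the probability that a block with more than $j$ vertices comes within distance $R$ of the root. Each vertex of an infinite block lies in arbitrarily large finite 2-connected subgraphs, so the limit has no infinite block.

Choose a spanning tree $\cT_n$ of $A_n$, and pass to a further subsequence along which it converges jointly with $A_n$ to a forest $\cT$. The path of $\cT_n$ between the ends of an edge stays in the block of that edge, so the bound above shows that $\cT$ is connected. In a tree with $N$ vertices, the edges with more than $j$ vertices on each side form a subtree with at most $N/j$ leaves. Hence at most $N/j$ vertices have three branches of more than $j$ vertices each. It follows that no vertex of $\cT$ has three infinite branches, so there are at most two infinite rays in $\cT$ from the root. Each ray changes blocks infinitely often, and does so at cut vertices. Deleting one distant such vertex from each ray leaves the root in a finite component. This gives infinitely many disjoint cutsets with at most $4d$ edges, and recurrence follows.

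For item 2, we have $a_n\to\infty$ because $\diam A_n\geq v(A_n)^{1/d}-1$. Convergence in law implies that $\cN_{\lfloor \epsilon a_n\rfloor}(A_n)$ is tight for each $\epsilon>0$. By Thm.~\ref{thm: global}, the largest diameter $\Delta_n$ of a block then satisfies $\Delta_n/a_n\to0$ in probability. Every vertex of a geodesic from $x$ to $y$ is within distance $\Delta_n$ of a vertex that lies on all paths from $x$ to $y$. Thus geodesic triangles in $A_n$, viewed as a metric graph, are $C(\Delta_n+1)$-slim, and Gromov's four-point condition holds with error $C(\Delta_n+1)$ \cite[Ch.~III.H.1]{BH99}. The limit is therefore a $0$-hyperbolic geodesic space, that is, a real tree.
\end{proof}

\section{Proofs of Thms.~\ref{thm: local}--\ref{thm: resistance}}

We treat the two models together by giving each animal a size $|A|$ and a weight $w(A)$. Sums over animals run over translation classes, and we put $W_n=\sum_{|A|=n}w(A)$.

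In model (P), let $|A|=v(A)$ and $w(A)=p^{e(A)}(1-p)^{b(A)}$, where $b(A)$ is the number of lattice edges that are not in $A$ but have an endpoint in $A$. This is the probability that $A$ is an open cluster, so $nW_n$ is the probability that the cluster of the origin has $n$ vertices. In model (U), let $|A|=e(A)$ and $w(A)=(2\lambda)^{-e(A)}$, where $\lambda\in(1,\infty)$ is the exponential growth rate of the number of animals with $n$ edges. In both cases $\PP_n(A)=w(A)/W_n$ when $|A|=n$.

The ratio limit theorem of Madras \cite[Thms.~1.1 and 2.2]{M99} (see also \cite[Thm.~5]{MP26}) states that $W_{n+1}/W_n$ converges to $\lim_n W_n^{1/n}>0$. This limit is $1/2$ in model (U). It is less than one in model (P), because the cluster size has an exponential tail for $p<p_c$ \cite[Thm.~6.75]{G99}. Therefore, for $n\geq1$,
\begin{equation}\label{eq: ratio}
W_{n+m}\leq Ce^{-cm}W_n\ \text{ for } m\geq0,\qquad W_{n-m}\leq C^mW_n\ \text{ for } 0\leq m<n.
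\end{equation}
Two further properties follow from the formulas for $w$. If $A\subset A'$ are animals and $A'$ has $i$ more edges than $A$, then it has at most $i$ more vertices, and
\begin{equation}\label{eq: energy}
C^{-i}\leq w(A')/w(A)\leq C^i.
\end{equation}
If $G$ is formed by joining vertex-disjoint animals $H_1,H_2$ with one lattice edge, then $b(G)\leq b(H_1)+b(H_2)$, so
\begin{equation}\label{eq: join}
w(H_1)w(H_2)\leq Cw(G)\quad\text{and}\quad |G|-|H_1|-|H_2|\in\{0,1\}.
\end{equation}

\subsection{Step 1: reduction to counting splits}\label{sec: reduction}

A \emph{split} of $A$ is an ordered partition $(V_1,V_2)$ of its vertices into nonempty sets such that $\#V_1\leq\#V_2$ and the subgraphs $A_1,A_2$ of $A$ induced by them are connected. The \emph{contacts} of the split are the lattice edges from $V_1$ to $V_2$, whether or not they are in $A$. Its \emph{cut} is the set of contacts that are in $A$. The cuts of splits are exactly the minimal edge cutsets.

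In a connected graph, two disjoint nonempty connected sets of vertices can be enlarged, one vertex at a time, to a partition into two connected sets. Applying this to two arcs of a cycle, we see that
\begin{equation}\label{eq: cycle}
\text{any two edges of a cycle lie in the cut of a common split.}
\end{equation}

Given parameters $j,r,M$ and an integer $k\geq1$, let $Z_k(A)=0$ if $\cN_r(A)>M$. Otherwise, let $Z_k(A)$ be the number of ordered pairs $(e,f)$ of edges, possibly equal, such that
\begin{enumerate}
\item each endpoint of $e$ is at $d_A$-distance at least $2r$ from each endpoint of $f$, and
\item $e$ and $f$ lie in the cut of some split with exactly $k$ contacts and $\#V_1\leq j$.
\end{enumerate}
We use two choices of the parameters, and attach numbers $\alpha,t$ to each:
\[
\begin{array}{lll}
\text{local case:} & 1\leq j<\infty,\ r=0,\ M=\infty, & (\alpha,t)=(n,j);\\[2pt]
\text{global case:} & j=\infty,\ 1\leq r,M<\infty, & (\alpha,t)=(M^3r,r).
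\end{array}
\]
In steps 2--4, we will prove that in both cases, for all $n,k\geq1$,
\begin{equation}\label{eq: main}
\EE_nZ_k\leq C\alpha\min\big\{C^k,\ te^{-ck}\big\}.
\end{equation}
For now we assume \eqref{eq: main} and derive the theorems. The minimum is at most $C^{\gamma k}(te^{-ck})^{1-\gamma}$ for any $\gamma\in(0,1)$. Fixing $\gamma$ so small that this is summable in $k$, we obtain
\begin{equation}\label{eq: summed}
\EE_n Z\leq C\alpha t^{1-\gamma},\quad\text{where } Z=\sum_{k\geq1}Z_k.
\end{equation}

For Thm.~\ref{thm: local} we need a deterministic fact, which is proved in the appendix.

\begin{Lemma}\label{lem: blocks}
In the local case with $j\geq2$, every animal $A$ satisfies
\[
Z(A)\geq\frac{j\,v(A)}{48d}\left(\frac{L_j(A)}{v(A)}-\frac6j\right)_+^2.
\]
\end{Lemma}

Under $\PP_n$ we have $n/d\leq v(A)\leq n+1$. The lemma, \eqref{eq: summed}, and the Cauchy--Schwarz inequality give $\EE_n[L_j(A)/v(A)]\leq 6/j+Cj^{-\gamma/2}$. This is the first claim of Thm.~\ref{thm: local}, with $\theta=\gamma/2$. If $L_j>0$ then $L_j>j$, so $\PP_n(L_j>0)\leq Cnj^{-1-\theta}$. This tends to zero for $j=\lfloor n^{1-\theta/2}\rfloor$, which proves the second claim.

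For Thm.~\ref{thm: global} we use the global case. On the event in question, some block contains a geodesic with $4r$ edges. Let $e$ be one of its first $r$ edges and $f$ one of its last $r$ edges. They lie on a common cycle, so by \eqref{eq: cycle} the pair $(e,f)$ is counted by $Z$. Hence $Z\geq r^2$. By \eqref{eq: summed} and Markov's inequality, the event has probability at most $CM^3r^{-\gamma}$.

For Thm.~\ref{thm: resistance} we use the local case with $j=n+1$. By \eqref{eq: main}, the probability that some split has at least $k$ contacts is at most $Cn^2e^{-ck}$. This proves the bound on cutsets. Next let $0\leq i<d_A(x,y)$, delete the ball of radius $i$ around $x$, and take the component of $y$. Its complement is connected, so the edges leaving it form a minimal cutset separating $x$ from $y$. These edges join the spheres of radii $i$ and $i+1$, so different values of $i$ give disjoint cutsets. The Nash-Williams inequality now gives the lower bound on $R_A(x,y)$. The upper bound holds in every graph.

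\subsection{Step 2: splits with few contacts}\label{sec: few}

It remains to prove \eqref{eq: main}, and we fix $n,k$ and the parameters $j,r,M$ for the rest of the section. We will modify the sides of a split several times, and the next definition records what is preserved. For $s\geq1$, an ordered pair $(H_1,H_2)$ of animals is \emph{$s$-admissible} if
\[
v(H_1)\leq\min\{j,v(H_2)\}+s,\qquad \diam H_1\geq2r,\qquad \cN_r(H_1)+\cN_r(H_2)\leq M+s.
\]
Each animal is given its own graph distance here, so admissibility does not depend on their relative position. A bridge of an animal is an edge whose removal disconnects it. An oriented bridge is $s$-admissible if its two sides, in order, form an $s$-admissible pair.

If a split witnesses that $(e,f)$ is counted by $Z_k(A)$, then
\begin{equation}\label{eq: admissible}
(A_1,A_2)\text{ is $2k$-admissible.}
\end{equation}
The first condition is clear. The second holds because $A_1\subset A$ contains an endpoint of each of $e$ and $f$. For the third, cover $A$ by at most $M$ balls of radius $r$, and follow a geodesic from any vertex toward the center of its ball. We reach either that center or an endpoint of the cut without changing sides. So it suffices to add the endpoints of the cut, of which there are at most $2k$, as new centers.

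\begin{Lemma}\label{lem: bridges}
In the global case, suppose that an animal $G$ has an $s$-admissible oriented bridge. Then $\diam G\leq(2r+1)(M+s)$, and $G$ has at most $(s+2)(2r+1)(M+s)^2$ such bridges.
\end{Lemma}

\begin{proof}
Fix a cover of $G$ by at most $M+s$ balls of radius $r$. A geodesic has at most $2r+1$ vertices in each ball, and this bounds the diameter.

Consider any $s$-admissible oriented bridge, with sides $G_1,G_2$. Since $\diam G_1\geq2r$, some vertex of $G_1$ is at distance more than $r$ from $G_2$. Therefore $G_1$ contains a center of the cover. Also $v(G)\leq2v(G_2)+s\leq(s+2)v(G_2)$. Now fix a geodesic from each center to each vertex of $G$. At least $v(G)/(s+2)$ of them cross our bridge from $G_1$ to $G_2$, while their total length is at most $(M+s)v(G)\diam G$. Dividing gives the bound.
\end{proof}

For each triple $(A,e,f)$ counted by $Z_k$, with $|A|=n$, choose a witnessing split. Delete all edges of its cut except $e$. The result is an animal $G$ with $\max\{1,n-k\}\leq|G|\leq n$, in which $e$ is a $2k$-admissible oriented bridge. By \eqref{eq: energy}, $w(A)\leq C^kw(G)$.

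The animal $G$ and the oriented bridge determine the split, and so its $k$ contacts. They therefore arise from at most $k2^k$ triples. Given $G$, the number of choices for the oriented bridge is at most $2n$ in the local case, and at most $Ck^3M^2r$ in the global case by Lem.~\ref{lem: bridges}. Summing over $G$ and using \eqref{eq: ratio}, we get $W_n\EE_nZ_k\leq C^k\alpha W_n$. This is the first bound in \eqref{eq: main}.

\subsection{Step 3: decoupling the two sides}\label{sec: decouple}

We now consider ordered pairs $(H_1,H_2)$ of animals that may overlap, modulo translating both by the same vector. A pair has weight $w(H_1)w(H_2)$ and size $|H_1|+|H_2|$. We write $w(\cP)$ for the total weight of a set $\cP$ of pairs. The \emph{interface} $I(H_1,H_2)$ is the set of vertices of $H_1$ within $\ell^1$-distance one of a vertex of $H_2$.

For $m\geq0$, let $\cP_m$ be the set of $(3k+m)$-admissible pairs of size $n+m$ that have at most $dm$ common edges and satisfy
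\begin{equation}\label{eq: interface}
\frac{k}{2d}\leq\#I(H_1,H_2)\leq(2d+1)(k+m).
\end{equation}
The goal of this step is to show that
\begin{equation}\label{eq: decouple}
W_n\EE_nZ_k\leq C\sum_{m\geq0}(k+m)^2w(\cP_m).
\end{equation}
For a split with $k$ contacts, write $S$ for the set of endpoints of contacts in $V_1$, so that $k/(2d)\leq\#S\leq k$.

In model (U), given $(A,e,f)$ and a witnessing split, let $H_1=A_1$. Let $H_2$ be $A_2$ together with the edges of the cut and their endpoints. This pair has size $n$, weight $w(A)$, and no common edges. It is $3k$-admissible by \eqref{eq: admissible}. Its interface contains $S$ and lies within distance one of $S$, so the pair is in $\cP_0$. It determines $A=H_1\cup H_2$, and both $e$ and $f$ have an endpoint in the interface. Thus at most $Ck^2$ triples give the same pair, and \eqref{eq: decouple} follows.

In model (P), the two sides share closed edges, and their weights do not factor. We use the following lemma instead. Without the event $\mathcal D$, it is a known form of the van den Berg--Kesten inequality \cite{BK85,BF87}, and the proof is the usual replacement of one edge at a time. We identify a configuration with its set of open edges.

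\begin{Lemma}\label{lem: BK}
Let $\omega,\omega'$ be independent Bernoulli$(p)$ configurations on a finite set $E$. Let $\mathcal F$ be a family of pairs $(F_1,F_2)$ of disjoint subsets of $E$, and let $\mathcal D$ be a decreasing event. Then
\[
\PP\big(\omega\in\mathcal D,\ \exists(F_1,F_2)\in\mathcal F: F_1\cup F_2\subset\omega\big)\leq\PP\big(\omega\in\mathcal D,\ \exists(F_1,F_2)\in\mathcal F: F_1\subset\omega,\ F_2\subset\omega'\big).
\]
\end{Lemma}

\begin{proof}
Enumerate $E$ as $g_1,g_2,\dots$, and let $\omega^{i}$ agree with $\omega'$ on $g_1,\dots,g_i$ and with $\omega$ elsewhere. Let $\mathcal E_i$ be the event that $F_1\subset\omega$ and $F_2\subset\omega^i$ for some $(F_1,F_2)\in\mathcal F$. It suffices to show that $\PP(\omega\in\mathcal D,\mathcal E_{i-1})\leq\PP(\omega\in\mathcal D,\mathcal E_i)$.

Condition on all variables other than $a=\omega(g_i)$ and $a'=\omega'(g_i)$. Consider the members of $\mathcal F$ whose requirements are met away from $g_i$. If there are none, or if one of them does not use $g_i$, then $\mathcal E_{i-1}=\mathcal E_i$. Otherwise $\mathcal E_{i-1}=\{a=1\}$, and by disjointness $\mathcal E_i$ contains $\{a=1\}$ or $\{a'=1\}$. Since $\mathcal D$ is decreasing, the conditional probability of $\{\omega\in\mathcal D,a=1\}$ is at most that of $\{\omega\in\mathcal D,a'=1\}$.
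\end{proof}

Given $(A,e,f)$ and a witnessing split, translate so that the endpoint of $e$ in $V_1$ is the origin. Let $u$ be the other endpoint of $e$, and let $y$ be the endpoint of $f$ in $V_1$. For fixed $u,y$, let $\mathcal A_{u,y}$ be the set of animals $A$ that arise in this way, and let $\mathcal F_{u,y}$ be the finite set of the corresponding pairs $(A_1,A_2)$. Writing $\mathcal C(x,\omega)$ for the open cluster of $x$, we have
\[
W_n\EE_nZ_k\leq2d\sum_{u,y}\PP\big(\mathcal C(0,\omega)\in\mathcal A_{u,y}\big).
\]
If $\mathcal C(0,\omega)\in\mathcal A_{u,y}$, then both members of some pair in $\mathcal F_{u,y}$ are open. Moreover, there is no open path from $0$ to $y$ with fewer than $2r$ edges. Call the latter event $\mathcal D$. By Lem.~\ref{lem: BK}, the summand is at most the probability that
\begin{equation}\label{eq: product}
\omega\in\mathcal D,\ \text{ and }\ A_1\subset\mathcal C(0,\omega),\ A_2\subset\mathcal C(u,\omega')\ \text{ for some }(A_1,A_2)\in\mathcal F_{u,y}.
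\end{equation}

The clusters $H_1=\mathcal C(0,\omega)$ and $H_2=\mathcal C(u,\omega')$ are a.s.\ finite, and they take given values with probability $w(H_1)w(H_2)$. Suppose that \eqref{eq: product} holds, and call the vertices of $H_i$ outside $A_i$ \emph{extra}. In total there are $m=|H_1|+|H_2|-n$ extra vertices. We check that $(H_1,H_2)\in\cP_m$.
\begin{enumerate}
\item Every common vertex is extra in $H_1$ or in $H_2$. So there are at most $m$ common vertices, and at most $dm$ common edges.
\item The interface contains $S$. Each of its other vertices is extra in $H_1$ or within distance one of an extra vertex of $H_2$. This gives \eqref{eq: interface}.
\item Since $0,y\in H_1$ and $\omega\in\mathcal D$, we have $\diam H_1\geq2r$. The other two conditions for admissibility follow from \eqref{eq: admissible}, using the extra vertices as additional centers.
\end{enumerate}
Finally, $0$ and $y$ belong to the interface, and $u$ is a neighbor of $0$. When we sum over $u$ and $y$, each translation class in $\cP_m$ therefore appears at most $2d(\#I(H_1,H_2))^2$ times. This proves \eqref{eq: decouple} in model (P).

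\subsection{Step 4: application of Lem.~\ref{lem: translates}}\label{sec: reglue}

Let $T(s,m)$ be the total weight of the $s$-admissible pairs of size $n+m$ with nonempty interface. We first show that for $s\geq1$ and $m\geq0$,
\begin{equation}\label{eq: T}
T(s,m)\leq Cs^4e^{-cm}\alpha t\,W_n.
\end{equation}
As in the concatenation argument of Madras \cite{M95}, we join the two animals in many relative positions.

In the global case, given such a pair, let $i\geq0$ be the largest integer for which $H_1$ and $H_2+i\mathbf e_1$ are within distance one. Here $\mathbf e_1$ is the first coordinate vector. These two animals are vertex-disjoint, since otherwise $i+1$ would also qualify. Join them by a lattice edge to get an animal $G$ with an $s$-admissible oriented bridge. The original animals were within distance one, so $i\leq\diam G+1$. The pair is determined by $G$, the bridge, and $i$. By Lem.~\ref{lem: bridges}, at most $Cs^4M^3r^2$ pairs give the same $G$. Now \eqref{eq: T} follows from \eqref{eq: join} and \eqref{eq: ratio}.

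In the local case, fix the translation classes of $H_1$ and $H_2$ separately. Call a position of $H_1$ \emph{exposed} if it is at distance exactly one from $H_2$ and its largest first coordinate exceeds that of $H_2$. We have $v(H_1)+v(H_2)\leq n+m+2$. By Lem.~\ref{lem: translates}, the number of relative positions with nonempty interface is at most $C(n+m)$ times the number of exposed positions.

For each exposed position, join the two animals by a lattice edge to get $G$. Then $G$ and the new bridge determine both translation classes and the position. The lexicographically largest vertex $o$ of $G$ lies in $H_1$, so the side of the bridge containing $o$ has at most $j+s$ vertices. There are at most $j+s$ bridges of $G$ with this property. Indeed, if we take one whose side containing $o$ is largest, then all the others lie inside that side. By \eqref{eq: join},
\[
T(s,m)\leq C(n+m)(j+s)(W_{n+m}+W_{n+m+1}),
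\]
and \eqref{eq: T} again follows from \eqref{eq: ratio}.

Next we gain a factor that is exponentially small in $k$. The argument is a multi-valued map of the kind used in pattern theorems \cite{K63,M99}: a pair with a large interface and few common edges can be given more common edges in many ways. Let $K\geq2d+2$ be an even integer to be chosen, and put $h=\lfloor k/(2dK)\rfloor$. We claim that for large $K$,
\begin{equation}\label{eq: repel}
w(\cP_m)\leq e^{-h}\sum_{i=0}^{2h}T(3k+m+2h,\ m+i)\quad\text{if } h\geq1\text{ and } dm\leq h.
\end{equation}

To see this, take $(H_1,H_2)\in\cP_m$. Its interface has at least $Kh>2d+1$ vertices, so neither animal is a single vertex. At least $Kh/2$ edges of $H_1$ have an endpoint in the interface, and at least $(K/2-1)h$ of them are not in $H_2$. Choose a set $Y$ of $h$ such edges. There are at least $(K/2-1)^h$ choices. For each edge of $Y$, pick an endpoint $x$ in the interface. Add the edge to $H_2$, and if $x\notin H_2$, also add a lattice edge from $x$ to $H_2$.

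This produces an animal $H_2'\supset H_2$ with at most $2h$ new edges. The pair $(H_1,H_2')$ is counted in the sum in \eqref{eq: repel}, and $w(H_2)\leq C^{2h}w(H_2')$ by \eqref{eq: energy}. It has at most $3h$ common edges, and these include $Y$. Every new edge shares an endpoint with a common edge, so the new edges lie in a set of at most $12dh$ edges determined by $(H_1,H_2')$. Thus $(H_1,H_2')$ arises from at most $2^{3h+12dh}$ choices of $(H_2,Y)$. We conclude that
\[
(K/2-1)^hw(\cP_m)\leq\big(2^{3+12d}C^2\big)^h\sum_{i=0}^{2h}T(3k+m+2h,\ m+i),
\]
where $C$ does not depend on $K$. Fixing $K$ large gives \eqref{eq: repel}.

We can now finish. If $h\geq1$ and $dm\leq h$, we combine \eqref{eq: repel} with \eqref{eq: T}. Otherwise $m\geq h/d$, and we apply \eqref{eq: T} directly to $w(\cP_m)\leq T(3k+m,m)$. In both cases,
\[
w(\cP_m)\leq C(k+m)^4e^{-c(k+m)}\alpha t\,W_n.
\]
Placing this in \eqref{eq: decouple} gives $\EE_nZ_k\leq C\alpha te^{-ck}$, which is the second bound in \eqref{eq: main}. The three theorems are now proved, apart from Lems.~\ref{lem: blocks} and \ref{lem: translates}.

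\section{Lemma on translates of connected sets}

Here we prove the inequality used in the local case of step 4. Let $P,Q\subset\Z^d$ be nonempty, finite and connected. Say that $x\in\Z^d$ is \emph{touching} if $P+x$ is within $\ell^1$-distance one of $Q$. Say that it is \emph{exposed} if this distance equals one and the largest first coordinate in $P+x$ exceeds the largest first coordinate in $Q$. There can be order $\#P\cdot\#Q$ touching vectors. The lemma shows that in this situation there are also many exposed ones.

\begin{Lemma}\label{lem: translates}
If $X$ is the set of exposed vectors, then the number of touching vectors is at most $6d(2d+1)(\#P+\#Q)\#X$.
\end{Lemma}

\begin{proof}
Translate $P$ and $Q$ so that the largest first coordinate in each is zero. Let $\Omega=Q-P$ be the set of $x$ for which $P+x$ meets $Q$. The touching vectors are those within distance one of $\Omega$, so there are at most $(2d+1)\#\Omega$ of them. The set $X$ consists of the $x\notin\Omega$ that are adjacent to $\Omega$ and have $x_1\geq1$.

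Put $\Omega_+=\{x\in\Omega:x_1\geq0\}$. Every line parallel to $\mathbf e_1$ that meets $\Omega_+$ contains a point of $X$, just beyond its last point in $\Omega$. So there are at most $\#X$ such lines. Since $P$ is connected, all $x\in\Omega$ have $x_1\leq\#P-1$. Therefore $\#\Omega_+\leq\#P\cdot\#X$.

Next we count the lattice edges from a point $y\in\Omega_+$ to a point $x\notin\Omega_+$. If $x_1\geq1$ then $x\in X$, and there are at most $2d\#X$ such edges. Otherwise $y_1\in\{0,1\}$, which leaves at most $2\#X$ choices for $y$. In total there are at most $6d\#X$ edges.

Finally, fix $q_0\in Q$ with first coordinate zero. Then $q_0-P\subset\Omega_+$, and so
\[
\Omega\subset\bigcup_{q\in Q}(q-q_0+\Omega_+).
\]
List the points of $Q$ so that each one after the first is adjacent to an earlier one. Each set in the union after the first is then a unit translate of an earlier set, so it adds at most $6d\#X$ new points. Hence $\#\Omega\leq(\#P+6d\#Q)\#X$, which implies the lemma.
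\end{proof}

\appendix

\section{Splits of graphs with large blocks}

In this appendix we prove Lem.~\ref{lem: blocks}. Write $N=v(A)$, and call a block \emph{large} if it has more than $j$ vertices. We may assume that there is a large block. Call a set $U$ of vertices \emph{removable} if $\#U\leq j$ and both $U$ and its complement are nonempty and connected in $A$.

\subsection{Covering the large blocks}

We first show that
\begin{equation}\label{eq: cover}
\begin{array}{c}
\text{all but at most $6N/j$ vertices of large blocks are covered}\\
\text{by a family of at most $24dN/j$ disjoint removable sets.}
\end{array}
\end{equation}
Fix a spanning tree $\cT$ of $A$. For each block $B$, the intersection $\cT\cap B$ is a spanning tree of $B$.

Root $\cT$, and repeatedly select a deepest vertex whose remaining subtree has more than $j$ vertices, deleting that subtree each time. The set $\Sigma_0$ of selected vertices has at most $N/j$ elements, and each component of $\cT\setminus\Sigma_0$ has at most $j$ vertices. Thus every large block meets $\Sigma_0$. Let $\cT_0$ be the smallest subtree containing $\Sigma_0$. Let $\Sigma_1$ consist of $\Sigma_0$ and the vertices of degree at least three in $\cT_0$, so that $\#\Sigma_1\leq2N/j$. The set $\Sigma_1$ divides $\cT_0$ into $\#\Sigma_1-1$ paths, which we call segments.

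Suppose that a large block $B$ contains an edge of a segment. The tree path from this edge to a vertex of $B\cap\Sigma_0$ lies in $B\cap\cT_0$. So $B$ meets the segment in a subpath containing its first or last edge. Each segment has at most two such subpaths. Add their endpoints to $\Sigma_1$ to obtain a set $\Sigma$ with $\#\Sigma\leq6N/j$.

The forest $\cT\setminus\Sigma$ has at most $12dN/j$ components. Let $D$ be one that contains a vertex of a large block $B$. At most two edges of $\cT$ leave $D$, since otherwise $D$ would contain a vertex of degree at least three in $\cT_0$. If $A\setminus D$ is connected, then $D$ is removable.

Otherwise $A\setminus D$ has two components $K_a$ and $K_b$, and the two tree edges leaving $D$ end at vertices $a\in K_a$ and $b\in K_b$ of $\Sigma$. The tree path from $a$ to $b$ has its interior in $D$, so it lies in a single segment. Since $\cT\cap B$ is connected and is not contained in $D$, it contains the first or last edge of this path. The intersection of $B$ with the segment has its endpoints in $\Sigma$, so it contains the whole path. In particular $a,b\in B$.

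There are thus two internally disjoint paths from $a$ to $b$. They contain disjoint paths in $D$, each adjacent in $A$ to both $K_a$ and $K_b$. Enlarge these to a partition of $D$ into two connected sets. Each of the two is removable, because the other connects $K_a$ to $K_b$. This proves \eqref{eq: cover}.

\subsection{Counting pairs of edges}

Let $U$ be one of the sets in \eqref{eq: cover}, and let $b_U$ be the number of its vertices that lie in large blocks. Let $E_U$ be the set of edges of large blocks with an endpoint in $U$. Every vertex of a large block has degree at least two in it, so $\#E_U\geq b_U$.

Contract the complement of $U$ to a single vertex $\ast$, discarding loops and keeping parallel edges. We regard two parallel edges as a cycle. A large block is not contained in $U$, so each $e\in E_U$ lies on a cycle of $A$ that leaves $U$. After the contraction, $e$ lies on a cycle through $\ast$. Since $U$ is connected, any two edges at $\ast$ lie on a common cycle. Therefore all of $E_U$ lies in one block of the contracted graph.

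Let $e,f\in E_U$. The argument for \eqref{eq: cycle} gives a partition of the contracted graph into two connected sets, with both $e$ and $f$ joining one to the other. The set not containing $\ast$ is a subset of $U$. Its complement in $A$ is connected, because the complement of $U$ is. So $e$ and $f$ lie in the cut of a split of $A$ whose smaller side has at most $j$ vertices, and $(e,f)$ is counted by $Z$.

An edge belongs to $E_U$ for at most two sets $U$. By \eqref{eq: cover} and the Cauchy--Schwarz inequality,
\[
Z(A)\geq\frac12\sum_Ub_U^2\geq\frac{j}{48dN}\Big(\sum_Ub_U\Big)^2\geq\frac{j}{48dN}\Big(L_j(A)-\frac{6N}j\Big)_+^2.
\]
This is the statement of Lem.~\ref{lem: blocks}. \qed

\subsection{Concluding remarks}

The assumption $p<p_c$ enters through \eqref{eq: ratio} and the finiteness of clusters. Some such assumption should be needed for Thm.~\ref{thm: global}, since critical planar clusters contain circuits on all scales. Our exponent $\theta$ comes from interpolating between the two bounds in \eqref{eq: main}, and we do not expect it to be sharp. Step 2 uses the freedom to delete an edge while keeping its endpoints, so the proof does not cover site animals or site percolation.

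\begin{Question}
Do Thms.~\ref{thm: local} and \ref{thm: global} hold with an exponent $\theta$ that does not depend on $p<p_c$? Is the local limit in Cor.~\ref{cor: limits} unique?
\end{Question}

\end{document}
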